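\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\let\Im\relax
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\ee}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\sg}{\mathfrak s}
\newcommand{\tp}{\mathfrak t}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}

\title{\bf Optimal Delocalization for Eigenvectors of Arbitrary Polynomials in Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
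\maketitle

\begin{abstract}
We prove that the unit eigenvectors of every non-constant noncommutative polynomial in $N\times N$ Wigner matrices, i.i.d.\ matrices and their adjoints satisfy the optimal bound $\|u\|_\infty\le C\sqrt{\log N/N}$. The polynomial need not be self-adjoint, no part of the spectrum is excluded, and the matrix entries only need to have finite moments. The bound holds in any deterministic orthonormal basis. It holds for all polynomials of a given degree on one event of probability $1-N^{-D}$, so the coefficients may depend on $N$ and on the matrices themselves.

The proof uses no information about the limiting spectrum. We show that every subspace of bounded dimension on which the matrices fail to expand is delocalized, by combining a random, matrix-valued choice of spectral scale with a determinant identity.
\end{abstract}

\section{Introduction}

A uniformly distributed unit vector $u$ in dimension $N$ satisfies
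\begin{equation}\label{eq:intro}
\|u\|_\infty\le C\sqrt{\frac{\log N}{N}}
\end{equation}
with high probability, and this order is exact. Eigenvectors of Gaussian ensembles inherit \eqref{eq:intro} from rotational invariance. One expects the same bound for mean-field random matrices that have no such invariance.

For Wigner matrices, delocalization goes back to Erd\H{o}s, Schlein and Yau \cite{ESY}. The order \eqref{eq:intro} was reached in \cite{VW,BL}, and the fluctuations of the largest entry are now known \cite{Osman}; see \cite{HK} for sparse graphs. For non-Hermitian matrices with independent sub-Gaussian entries, Rudelson and Vershynin \cite{RV} obtained the bound $(\log N)^{9/2}/\sqrt N$. Cipolloni and Landon \cite{CL} then proved \eqref{eq:intro} for an i.i.d.\ matrix with finite moments, in any deterministic basis. Their work is our starting point. Its proof follows the resolvent along characteristics, and uses precise asymptotics for the solution of the Dyson equation near the unit circle.

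Much less is known for the matrices obtained from these ensembles by taking sums and products, which are the basic models of free probability. Erd\H{o}s, Kr\"uger and Nemish \cite{EKN}, extending work of Anderson \cite{And}, proved the bound $N^{-1/2+\eps}$ for the bulk eigenvectors of a self-adjoint polynomial, provided that the solution of an associated Dyson equation is bounded and stable. They verified these hypotheses for homogeneous quadratic polynomials and for symmetrized products. Local laws are also available at the edge for quadratic polynomials \cite{FKN}, for products of i.i.d.\ matrices \cite{Nem} and for elliptic matrices \cite{AK}; see also the recent preprint \cite{BU} on bulk universality. For non-self-adjoint polynomials even the convergence of the global eigenvalue distribution is recent \cite{CGH,Han1,Han2,CKMYZ}. A general polynomial can have points where the density of states vanishes or blows up and where the Dyson equation is unstable. As far as we know, no delocalization estimate covering the entire spectrum of an arbitrary polynomial was available, even with a loss of $N^\eps$.

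We show that, with probability at least $1-N^{-D}$, \emph{every unit vector annihilated by a nonzero polynomial of bounded degree satisfies \eqref{eq:intro}}, in any given deterministic basis. The delocalization theorem of \cite{CL} is the case of the polynomials $X-z$ and $X^*-\bar z$. Our result goes further in three ways.
\begin{enumerate}
\item[(i)] It applies to all polynomials, self-adjoint or not, in any fixed number of real or complex Wigner and i.i.d.\ matrices and their adjoints. The entries may be discrete.
\item[(ii)] It applies to all eigenvectors, including those at edges and at singularities of the density of states, with no stability hypothesis.
\item[(iii)] Neither the constant nor the exceptional event depends on the coefficients. In particular the bound is uniform through all crossovers, such as the one from Hermitian to non-Hermitian matrices.
\end{enumerate}
For sub-Gaussian entries we also obtain optimal bounds on all order statistics of the coordinates, and hence on all $\ell^p$ norms.

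\subsection{Methodology}

As usual \cite{HT}, we replace a polynomial equation in matrices $S_1,\dots,S_n$ by a linear system
\[
Lv=0,\qquad L=A\otimes I+\sum_k B_k\otimes S_k,\qquad v\in\cc^r\otimes\cc^N,
\]
with $r\times r$ coefficients. We are free to change basis both among the unknowns and among the equations. We use the first freedom to make the $r$ components of $v$ orthonormal. We use the second to make the partial trace of $(1+LL^*)^{-1}$ equal to $KI_r$, with $K$ of order $\log N$. For $r=1$ this is an empirical version of the choice $N\eta\rho\asymp\log N$ in \cite{CL}. In general $\eta$ becomes a random positive matrix, which may be very badly conditioned. We find it by minimizing a log-determinant, as in Tyler's estimator \cite{Tyler}, Forster's transform \cite{Forster} and operator scaling \cite{GGOW}.

In this normalization the Schur complement formula yields a single $r\times r$ matrix $F$ such that $\sum_{i\in E}v_i^*Fv_i\le C$ for sets $E$ of about $\log N$ sites. Delocalization follows if $F\ge cN/K$. We prove this without solving the Dyson equation. Summing the preceding inequality over a partition of the sites gives the \emph{upper} bound $\Tr F\le CN/K$. A determinant identity, together with the fact that overdetermined systems have no approximate solutions with orthonormal components, gives $\det F\ge c(N/K)^r$. Hence all eigenvalues of $F$ are of order $N/K$.

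Since the normalization is random, concentration is needed for all coefficients at once. This follows from Warren's bound on sign patterns of polynomials \cite{Warren}. To pass from coordinates to arbitrary directions, we compare with the ensemble whose entries have been multiplied by random signs. We iterate the comparison as in \cite{EX,CL}. The third moments do not match, and we handle them by a parity argument in the spirit of \cite{KY}.

\subsection{Notations and conventions}

We write $[N]=\{1,\dots,N\}$. The symbol $\|\cdot\|$ denotes the Euclidean norm or the operator norm, $\|\cdot\|_\HS$ the Hilbert--Schmidt norm, $M^\tp$ the transpose, and $\Pi_U$ the orthogonal projection onto $U$. Traces are not normalized. For $M:\cc^r\otimes\cc^N\to\cc^s\otimes\cc^N$ and $x,y\in\cc^N$ we define the $s\times r$ matrices
\[
M_{xy}=(I\otimes x)^*M(I\otimes y),\qquad M_{ij}=M_{e_ie_j},\qquad [M]=\sum_jM_{jj},
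\]
and $M_{EE}=(M_{ij})_{i,j\in E}$ for $E\subset[N]$. We omit tensor factors equal to the identity when no confusion can arise.

Constants $c,C>0$ may depend on $n$, on the dimension bound $d$, on the moment bounds and on the exponent $D$. They do not depend on $N$ or on the coefficients of a polynomial or pencil. An event holds with overwhelming probability if, for each $D$, its complement has probability at most $N^{-D}$ for large $N$. In the proofs $N$ is always large; bounded values of $N$ are covered by increasing $C$.

\section{Main results}

It is convenient to decompose all matrices into real symmetric and antisymmetric parts. As the coefficients of our polynomials are arbitrary, we do not divide by $\sqrt N$.

\begin{definition}\label{def:model}
Fix $n\ge1$ and signs $\sg_1,\dots,\sg_n\in\{\pm1\}$. A \emph{Wigner family} is a tuple $S=(S_1,\dots,S_n)$ of real $N\times N$ random matrices with $S_k^\tp=\sg_kS_k$, such that the vectors $\xi_{ij}=(S_k(i,j))_{k\in[n]}\in\rr^n$, $i\le j$, are independent and satisfy
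\[
\ee\,\xi_{ij}=0,\quad \ee\,\xi_{ij}\xi_{ij}^\tp=I_n\quad(i<j),\qquad\quad
\ee\|\xi_{ij}\|^p\le C_p\quad(i\le j,\ p\in\mathbb N).
\]
\end{definition}

The matrices $S_k$ need only be uncorrelated, and the entries need not be identically distributed. A real Wigner matrix is a family with $n=1$, and a complex one has the form $(S_1+\ii S_2)/\sqrt2$. A real i.i.d.\ matrix $X$ with centered entries of variance one gives the family $(X\pm X^\tp)/\sqrt2$. For a complex i.i.d.\ matrix with $\ee X_{ij}^2=0$ we do the same with the real and imaginary parts of the entries of $\sqrt2X$. Independent families can be concatenated. Thus a non-constant polynomial in independent Wigner matrices, i.i.d.\ matrices and their adjoints is a non-constant polynomial in a Wigner family.

Let $\mathcal P_q$ be the set of nonzero complex polynomials of degree at most $q$ in $n$ noncommuting variables.

\begin{thm}\label{thm:main}
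Let $S$ be a Wigner family. For any $q\ge1$ and $D>0$ there is $C>0$ such that, for all $N\ge2$ and every deterministic unit vector $x\in\cc^N$,
\[
\pp\left(\sup_{P\in\mathcal P_q}\ \sup_{0\ne u\in\ker P(S)}\frac{|\langle x,u\rangle|}{\|u\|}\ge C\sqrt{\frac{\log N}{N}}\right)\le N^{-D}.
\]
\end{thm}

For a non-constant polynomial $p$, the choices $P(S)=p(S)-z$ and $P(S)=p(S)^*-\bar z$ cover all right and left eigenvectors. A union bound over $x$ gives \eqref{eq:intro} in any deterministic orthonormal basis. The choice $P=\prod_{a\le m}(p-z_a)$ covers every vector in every invariant subspace of $p(S)$ of bounded dimension $m$, however close to parallel the eigenvectors spanning it may be.

The order is optimal for each fixed $p$. Indeed, take a Gaussian family that is invariant under orthogonal conjugation, and a uniformly chosen unit vector in a uniformly chosen eigenspace of $p(S)$. Its law is orthogonally invariant, so its largest entry is of order $\sqrt{\log N/N}$. Some bound on the degree is also necessary: if $n\ge2$ and $n^q>N$, every vector lies in $\ker P(S)$ for some $P\in\mathcal P_q$. We do not identify the best constant $C$.

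Theorem~\ref{thm:main} follows from a geometric statement. Call a nonzero subspace $U\subset\cc^N$ \emph{non-expanding} if
\[
\dim(U+S_1U+\dots+S_nU)\le n\dim U.
\]
Let $\mathcal U_d$ be the random set of non-expanding subspaces of dimension at most $d$.

\begin{thm}\label{thm:sub}
Let $S$ be a Wigner family. For any $d\ge1$ and $D>0$ there is $C>0$ such that, for all $N\ge2$ and every deterministic unit vector $x\in\cc^N$,
\[
\pp\left(\sup_{U\in\mathcal U_d}\|\Pi_Ux\|\ge C\sqrt{\frac{\log N}{N}}\right)\le N^{-D}.
\]
\end{thm}

\begin{thm}\label{thm:profile}
Suppose in addition that the $\xi_{ij}$ are uniformly sub-Gaussian. For any $q,d,D$ there is $C>0$ such that the following holds with probability at least $1-N^{-D}$. Every unit vector $u$ that belongs to some $U\in\mathcal U_d$, or to $\ker P(S)$ for some $P\in\mathcal P_q$, satisfies
\[
\sum_{i\in E}|u_i|^2\le C\frac{|E|}{N}\log\frac{eN}{|E|}\quad(\emptyset\ne E\subset[N]),\qquad
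\|u\|_p\le C\sqrt p\,N^{\frac1p-\frac12}\quad(p\ge2).
\]
\end{thm}

\begin{rem}[Kronecker matrices]
By Lemma~\ref{lem:alg}(ii), Theorem~\ref{thm:sub} also gives \eqref{eq:intro} for every eigenvector of every matrix $A\otimes I+\sum_kB_k\otimes S_k$ with $d\times d$ coefficients, unless its eigenspace has dimension at least $N$. The example $A\otimes I$ shows that this exception is needed.
\end{rem}

\section{Proof of Theorem \ref{thm:main} by scaling}

\subsection{Pencils and Hermitization}

An $s\times r$ \emph{pencil} is an operator $L=A\otimes I+\sum_kB_k\otimes S_k$ with $A,B_k\in\cc^{s\times r}$. It has size at most $d$ if $r,s\le d$. A vector $v\in\cc^r\otimes\cc^N$ has components $v^1,\dots,v^r\in\cc^N$ and values $v_1,\dots,v_N\in\cc^r$ at the sites. We call $v$ a \emph{frame} if its components are orthonormal, that is, if $\sum_iv_iv_i^*=I_r$.

The Hermitization of $L$ and its resolvent at $\ii$ are
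\[
H=\begin{pmatrix}0&L\\L^*&0\end{pmatrix},\qquad
G=(H-\ii)^{-1}=\begin{pmatrix}\ii Q&T^*\\T&\ii R\end{pmatrix},
\]
where $Q=(1+LL^*)^{-1}$, $R=(1+L^*L)^{-1}$ and $T=L^*Q$. The spectral scale is absorbed into the coefficients. We have $\|G\|\le1$ and $GG^*=G^*G=\Im G=Q\oplus R$. For square pencils $\Tr Q=\Tr R$. Note that $H$ is itself a pencil, in which the coefficient of $S_k$ is
\[
\cB_k=\begin{pmatrix}0&B_k\\ \sg_kB_k^*&0\end{pmatrix}.
\]
If $v$ is a frame spanning $U$ and $Lv=0$, then $Rv=v$. Hence $vv^*\le rR$, and
\begin{equation}\label{eq:dom}
\|\Pi_Ux\|^2\le r\Tr R_{xx},\qquad \sum_{i\in E}\|\Pi_Ue_i\|^2\le r\|R_{EE}\|.
\end{equation}
The following deterministic facts are proved in Appendix~\ref{app:alg}.

\begin{lem}\label{lem:alg}
\begin{enumerate}
\item[\rm(i)] If $P\in\mathcal P_q$ and $0\neq u\in\ker P(S)$, then $u$ belongs to a non-expanding subspace of dimension at most $1+n+\dots+n^{q-1}$.
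\item[\rm(ii)] If a pencil $L$ satisfies $\dim\ker L<N$, then the components of any nonzero vector in $\ker L$ span a non-expanding subspace.
\item[\rm(iii)] Let $\delta\ge2d/N$, and suppose that $\|\Pi_Ue_j\|^2\le\delta$ for all $U\in\mathcal U_{2d}$. Then $\Tr(\Im G)_{jj}\le\delta\Tr\Im G$ for all pencils of size at most $d$.
\end{enumerate}
\end{lem}

For $E\subset[N]$, a superscript $(E)$ indicates that the rows and columns in $E$ have been deleted from every $S_k$. Put $W_k=(S_k(j,i))_{j\notin E,\,i\in E}$. The off-diagonal blocks of $L$ are $h=\sum_kB_k\otimes W_k$ and $g=\sum_k\sg_kB_k\otimes W_k^\tp$. The Schur complement formula reads
\[
(G_{EE})^{-1}=\begin{pmatrix}-\ii\alpha_E&\sigma_E\\ \sigma_E^*&-\ii\beta_E\end{pmatrix},
\]
where $\alpha_E=1+gR^{(E)}g^*$, $\beta_E=1+h^*Q^{(E)}h$ and $\sigma_E=L_{EE}-gT^{(E)}h$. Inverting it gives
\begin{equation}\label{eq:schur}
(Q_{EE})^{-1}=\alpha_E+\sigma_E\beta_E^{-1}\sigma_E^*,\quad
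(R_{EE})^{-1}=\beta_E+\sigma_E^*\alpha_E^{-1}\sigma_E,\quad
T_{EE}=\beta_E^{-1}\sigma_E^*Q_{EE}.
\end{equation}
Since $(R_{EE})^{-1}$ is a Schur complement of $1+L^*L$, every $v$ satisfies
\begin{equation}\label{eq:energy}
v_E^*(R_{EE})^{-1}v_E\le\|v\|^2+\|Lv\|^2,\qquad v_E=(v_i)_{i\in E}.
\end{equation}
We collect the fluctuations in the block matrix
\[
\Delta_E=\big(W_k^\tp G^{(E)}W_l-\delta_{kl}[G]\otimes I_E\big)_{k,l\in[n]}.
\]
Define $\Delta_E^Q,\Delta_E^R,\Delta_E^T$ in the same way with $Q,R,T$ in place of $G$. Their norms are at most $\|\Delta_E\|$. Let $\mathbf B$ be the block column $(B_k\otimes I_E)_k$ and $\widetilde{\mathbf B}$ the block row $(\sg_kB_k\otimes I_E)_k$. Then
\begin{equation}\label{eq:expand}
\begin{aligned}
\alpha_E&=1+\sum_kB_k[R]B_k^*+\widetilde{\mathbf B}\Delta_E^R\widetilde{\mathbf B}^*,\qquad
\beta_E=1+\sum_kB_k^*[Q]B_k+\mathbf B^*\Delta_E^Q\mathbf B,\\
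\sigma_E&=A-\sum_k\sg_kB_k[T]B_k+\sum_kB_k\otimes(S_k)_{EE}-\widetilde{\mathbf B}\Delta_E^T\mathbf B.
\end{aligned}
\end{equation}
We will use one consequence twice. Suppose that $v$ is a frame and that $[N]$ is partitioned into $m$ sets $E$ with $\|\Delta_E\|\le\delta$. The left side of \eqref{eq:energy} is at least $v_E^*\beta_Ev_E\ge\sum_{i\in E}\sum_kv_i^*B_k^*([Q]-\delta)B_kv_i$. Summing over the partition, we get
\begin{equation}\label{eq:basic}
\Tr\Big(([Q]-\delta)\sum_kB_kB_k^*\Big)\le m\,(r+\|Lv\|^2).
\end{equation}

\subsection{Estimates on the balanced scale}

The next two lemmas are proved in Appendix~\ref{app:conc}.

\begin{lem}\label{lem:conc}
Fix $d,D,\eps>0$ and a deterministic set $E\subset[N]$.
\begin{enumerate}
\item[\rm(i)] Suppose that the $\xi_{ij}$ with exactly one index in $E$ are uniformly sub-Gaussian, and let $|E|+\log N\le t\le N$. With probability at least $1-e^{-Dt}$, all pencils of size at most $d$ satisfy
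\[
\|\Delta_E\|\le C\big(\sqrt{t\Tr\Im G}+t\big).
\]
\item[\rm(ii)] Let $|E|\le2\log N$. With probability at least $1-N^{-D}$, all pencils of size at most $d$ satisfy
\[
\|\Delta_E\|\le C\big(\sqrt{\log N\,\Tr\Im G}+\log N\big)+N^\eps\max_{j\notin E}\big(\Tr(\Im G^{(E)})_{jj}\big)^{1/2}.
\]
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:exp}
For each $d$ there is $C_0$ such that the following holds with overwhelming probability. We have $\max_k\|S_k\|\le C_0\sqrt N$. Moreover $\|Lv\|\ge1/C_0$ for every $1\le r<d$, every $(r+1)\times r$ pencil with $N\sum_kB_kB_k^*\ge1$, and every frame $v\in\cc^r\otimes\cc^N$.
\end{lem}

The following deterministic statement is the center of the argument. It is proved in Section~\ref{sec:det}.

\begin{prop}\label{prop:det}
Suppose that $S$ satisfies the conclusion of Lemma~\ref{lem:exp}. There is $C_*=C_*(n,d,C_0)$ with the following property. Let $1\le K\le N/2$ and $\Lambda\ge1$. Let $\cE$ be a family of subsets of $[N]$ that contains all singletons and a partition of $[N]$ into at most $\Lambda N/K$ sets. Assume that, for all $E\in\cE$ and all square pencils of size at most $d$,
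\begin{equation}\label{eq:hyp}
\|\Delta_E\|\le\frac{\Tr Q+K}{4d},\qquad \max_k\|(S_k)_{EE}\|^2\le\frac{N}{C_*\Lambda^d}.
\end{equation}
Then for every frame $v$ spanning a subspace in $\mathcal U_d$ there is a square pencil $L$ with $Lv=0$, $[Q]=KI$ and $\|B_k\|^2\le C_*\Lambda N$, such that for all $E\in\cE$ and $k\in[n]$,
\begin{equation}\label{eq:concl}
\|R_{EE}\|\le C_*\Lambda^{d-1}\frac KN,\qquad
\|B_kT_{EE}\|^2+\|T_{EE}B_k\|^2\le C_*\Lambda^dK\Big(\frac1N+\|Q_{EE}\|\Big).
\end{equation}
\end{prop}

The last input converts coordinate bounds into isotropic ones. Let $E_1,E_2,\dots$ be the partition of $[N]$ into consecutive intervals of length $\ell=\lceil\log N\rceil$, the last one possibly shorter. Put $\eps_0=1/200$. We call a square pencil \emph{$C_2$-regular} if, for all $i,j,k,b$,
\begin{equation}\label{eq:regular}
N\Tr(\Im G)_{jj}\le N^{\eps_0},\qquad N\|G_{ji}\cB_k\|_\HS^2\le N^{\eps_0},\qquad N\|R_{E_bE_b}\|\le C_2\log N.
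\end{equation}

\begin{prop}\label{prop:iso}
For any $d,C_2,D$ there is $C_3$ such that the following holds. Let $x\in\rr^N$ be a deterministic unit vector with $|x_1|\ge\dots\ge|x_N|$, and let $L$ be a square pencil of size at most $d$ with deterministic coefficients. Then
\[
\pp\big(L\text{ is $C_2$-regular and }N\Tr R_{xx}\ge C_3\log N\big)\le N^{-D}
\]
for large $N$, uniformly in $x$ and in the coefficients.
\end{prop}

This is proved in Appendix~\ref{app:iso}. We can now deduce the main results.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sub}]
By Lemma~\ref{lem:alg}(i) it is enough to prove Theorem~\ref{thm:sub}. Splitting $x$ into real and imaginary parts and permuting the sites, we may assume that $x$ is as in Proposition~\ref{prop:iso}.

\emph{Step 1: a rough bound.} Let $\cE$ consist of the singletons, and take $K=\Lambda=N^{1/(4d)}$. Apply Lemma~\ref{lem:conc}(ii) with $\eps=1/(8d)$ and the trivial bound $\Tr(\Im G^{(E)})_{jj}\le2d$. Since $\Tr\Im G=2\Tr Q$, the first condition in \eqref{eq:hyp} holds with overwhelming probability. So does the second, by the moment assumption. By \eqref{eq:dom} and \eqref{eq:concl}, for every fixed $d$, with overwhelming probability
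\begin{equation}\label{eq:rough}
\sup_{U\in\mathcal U_d}\max_j\|\Pi_Ue_j\|^2\le CN^{-3/4}.
\end{equation}

\emph{Step 2: the optimal bound in the coordinate basis.} Let $\cE$ consist of the singletons, the pairs and the intervals $E_b$. For $E\in\cE$ the minor $S^{(E)}$ is a Wigner family. Apply \eqref{eq:rough} to it with $2d$ in place of $d$, and then use Lemma~\ref{lem:alg}(iii). With overwhelming probability, all pencils of size at most $d$ satisfy
\[
\max_j\Tr(\Im G^{(E)})_{jj}\le N^{-1/2}\Tr\Im G^{(E)}\le N^{-1/2}(\Tr\Im G+C|E|),
\]
where the last step is the rank inequality \eqref{eq:rank}. We insert this into Lemma~\ref{lem:conc}(ii) with $\eps=1/4$. With probability at least $1-N^{-D}$, the conditions \eqref{eq:hyp} then hold for all $E\in\cE$ with $K=C_1\log N$ and $\Lambda=2C_1$, if $C_1$ is large enough. Proposition~\ref{prop:det} and \eqref{eq:dom} give
\begin{equation}\label{eq:coord}
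\sup_{U\in\mathcal U_d}\max_j\|\Pi_Ue_j\|^2\le C\frac{\log N}{N}.
\end{equation}

\emph{Step 3: arbitrary directions.} Work on the event of Step 2 for the dimension bound $2d$. Let $v$ be a frame spanning $U\in\mathcal U_d$, and let $L$ be the pencil given by Proposition~\ref{prop:det}. Since $\Tr\Im G\le2dK$, Lemma~\ref{lem:alg}(iii) and \eqref{eq:coord} give $\Tr(\Im G)_{jj}\le C(\log N)^2/N$. For $E=\{i,j\}$, the four blocks of $G_{EE}\cB_k$ are, up to phases,
\[
(B_kT_{EE})^*,\qquad Q_{EE}B_k,\qquad R_{EE}B_k^*,\qquad T_{EE}B_k.
\]
By \eqref{eq:concl} and $\|B_k\|\le C\sqrt N$, we obtain $N\|G_{ji}\cB_k\|_\HS^2\le C(\log N)^4$. Also $N\|R_{E_bE_b}\|\le C\log N$. Finally, $Lv=0$ gives $\|A\|_\HS=\|Av\|\le CN$.

Round the entries of $A$ and $B_k$ to the grid $N^{-10}(\mathbb Z+\ii\mathbb Z)$. This changes $L$, and therefore $G$, by $O(N^{-9})$ in norm. The quantities in \eqref{eq:regular} and $N\Tr R_{xx}$ change by $o(1)$. So the rounded pencil is $C_2$-regular for some constant $C_2$, and its coefficients belong to a deterministic set of cardinality at most $N^C$. By Proposition~\ref{prop:iso} and a union bound over this set, outside an event of probability $N^{-D}$ we have $N\Tr R_{xx}\le C\log N$ for all $U$ at once. Now \eqref{eq:dom} completes the proof, as $D$ was arbitrary.
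\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
By Lemma~\ref{lem:alg}(i) we may assume that $u\in U\in\mathcal U_d$. Fix $s\in[N]$ and put $t=\lceil s\log(eN/s)\rceil\ge\max(s,\log N)$. For sets of size $s$ the claim is trivial if $t\ge cN$, so assume $t\le cN$ for a small constant $c$. Let $\cE$ consist of the singletons, all sets of size $s$, and a partition into at most $2N/t$ intervals of length at most $t$. Then $|\cE|\le3e^t$.

We use Lemma~\ref{lem:conc}(i) with parameter $2t$, and the standard bound $\pp(\|(S_k)_{EE}\|^2>Ct)\le e^{-Dt}$ for sub-Gaussian matrices of size at most $t$. After increasing $D$, a union bound gives \eqref{eq:hyp} with $K=C_1t$ and $\Lambda=2C_1$, simultaneously for all such $s$. The first claim follows from \eqref{eq:dom} and \eqref{eq:concl}. It implies that the $s$th largest of the $|u_i|^2$ is at most $C\log(eN/s)/N$. The second claim follows because $\sum_{s\le N}\log^{p/2}(eN/s)\le eN\Gamma(p/2+1)$.
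\end{proof}

\section{Proof of Proposition \ref{prop:det}}\label{sec:det}

Fix a frame $v$ spanning a non-expanding subspace of dimension $r\le d$. In this section $c$ and $C$ depend only on $n,d,C_0$, and $C_*$ is chosen large in terms of them. We first construct the pencil. We then introduce the matrix $F$, bound its trace from above, and bound its determinant from below.

\begin{lem}\label{lem:scale}
There is an $r\times r$ pencil $L$ with $Lv=0$ and $[Q]=KI_r$.
\end{lem}

\begin{proof}
The $(n+1)r$ vectors $v^a,S_kv^a$ span a space of dimension at most $nr$, so they satisfy $r$ independent linear relations. Taking these as the rows of $(A,B_1,\dots,B_n)$ gives a square pencil with $Lv=0$. If $y^*B_k=0$ for all $k$, then $y^*A=0$ by independence of the $v^a$, and so $y=0$. Thus $\sum_kB_kB_k^*$ is invertible. After a left multiplication we may assume that it equals $I_r$.

Let $\nu=\dim\ker L^*$. Apply \eqref{eq:basic} and \eqref{eq:hyp} to $\lambda L$, divide by $\lambda^2$, and let $\lambda\to\infty$. Since $\Tr(1+\lambda^2LL^*)^{-1}\to\nu$, we find $\nu-(\nu+K)/4\le0$. Hence $\nu\le K/3$.

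On positive definite $r\times r$ matrices consider
\[
\phi(Y)=\log\det(Y\otimes I+LL^*)-K\log\det Y.
\]
Choose $b>0$ with $LL^*\ge b(1-\Pi_{\ker L^*})$, and let $y_1\le\dots\le y_r$ be the eigenvalues of $Y$. The matrix $Y\otimes I+b(1-\Pi_{\ker L^*})$ is at least $y_1$, and is a perturbation of $(Y+b)\otimes I$ of rank $\nu$. By interlacing,
\[
\phi(Y)\ge\sum_{a=1}^r\big(N\log(y_a+b)-K\log y_a\big)+\nu\log y_1-\nu\log(y_r+b).
\]
As $\nu<K<N-\nu$, this tends to $+\infty$ when $y_1\to0$ or $y_r\to\infty$. Therefore $\phi$ has a minimizer $Y$, and differentiation gives $[(Y\otimes I+LL^*)^{-1}]=KY^{-1}$. The pencil $Y^{-1/2}L$ has the required properties.
\end{proof}

From now on $L$ is this pencil. Then $\Tr R=\Tr Q=rK$, so $[R]\le dK$, and $\|\Delta_E\|\le K/2$ for $E\in\cE$. Define the $r\times r$ matrices
\[
\alpha=1+K\sum_kB_kB_k^*,\qquad \beta=1+K\sum_kB_k^*B_k,\qquad \sigma=A-\sum_k\sg_kB_k[T]B_k,
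\]
and put $\gamma=n^2/(C_*\Lambda^d)$. Both $\|\alpha^{-1/2}\widetilde{\mathbf B}\|$ and $\|\mathbf B\beta^{-1/2}\|$ are at most $K^{-1/2}$. So \eqref{eq:expand} and \eqref{eq:hyp} give, for $E\in\cE$,
\begin{equation}\label{eq:compare}
\alpha_E\le(d+1)\alpha,\qquad \beta_E\ge\tfrac12\beta,\qquad \sigma_E=\sigma+J_E+\alpha^{1/2}O_E\beta^{1/2},
\end{equation}
where $J_E=\sum_kB_k\otimes(S_k)_{EE}$ and
\begin{equation}\label{eq:errors}
\|O_E\|\le\tfrac12,\qquad \|\alpha^{-1/2}J_E\|^2\le\gamma\frac NK,\qquad\|J_E\beta^{-1/2}\|^2\le\gamma\frac NK.
\end{equation}
We set
\[
F=\beta+\sigma^*\alpha^{-1}\sigma,\qquad F_E=\beta_E+\sigma_E^*\alpha^{-1}\sigma_E.
\]
Note that $F_E$ is defined with $\alpha$ rather than $\alpha_E$. By \eqref{eq:schur}, \eqref{eq:compare} and \eqref{eq:errors},
\begin{equation}\label{eq:FE}
F\otimes I_E\le4F_E+3\gamma\frac NK,\qquad F_E\le(d+1)(R_{EE})^{-1}.
\end{equation}
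By \eqref{eq:energy} we have $v_E^*F_Ev_E\le(d+1)r$. Since $v$ is a frame, summing over the partition in $\cE$ gives
\begin{equation}\label{eq:upper}
\Tr F=\sum_iv_i^*Fv_i\le C\Lambda\frac NK.
\end{equation}
As $KB_k^*B_k\le F$, this proves the bound on $\|B_k\|$ in the proposition.

For the determinant we need to compare the sizes of the rows and of the columns of $L$.

\begin{lem}\label{lem:cap}
Let $M=N\sum_kB_kB_k^*$ and $M'=A^*A+N\sum_kB_k^*B_k$. Their eigenvalues, in decreasing order, satisfy $\lambda_s(M')\ge c\lambda_s(M)$ for all $s\in[r]$.
\end{lem}

\begin{proof}
Suppose that $\lambda_s(M')<\eps^2\lambda_s(M)$ with $n\eps^2\le1/2$. Using the top $s$ eigenvectors of $M$, choose an $s\times r$ matrix $Z$ with $ZMZ^*=I_s$ and $\|Z\|^2=1/\lambda_s(M)$. Let $(V,V_\perp)$ be a unitary matrix of eigenvectors of $M'$, where $V$ consists of the top $s-1$ of them. Then $\|ZAV_\perp\|\le\eps$ and $\sqrt N\|ZB_kV_\perp\|\le\eps$. Consequently
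\[
\|ZLV_\perp\|\le(1+nC_0)\eps,\qquad N\sum_k(ZB_kV)(ZB_kV)^*\ge1-n\eps^2\ge\tfrac12.
\]
For $s=1$ the last sum vanishes, which is a contradiction. For $s\ge2$, apply the conclusion of Lemma~\ref{lem:exp} to the $s\times(s-1)$ pencil $2ZLV$ and the frame $V^*v$. Since $Lv=0$,
\[
\frac1{2C_0}\le\|ZLVV^*v\|=\|ZLV_\perp V_\perp^*v\|\le(1+nC_0)\eps\sqrt d.
\]
This is impossible for $\eps$ small enough.
\end{proof}

\begin{lem}\label{lem:lower}
We have $\det F\ge c(N/K)^r$.
\end{lem}

\begin{proof}
Let $\widetilde F=\alpha+\sigma\beta^{-1}\sigma^*$. Sylvester's identity $\det(1+XY)=\det(1+YX)$ gives
\begin{equation}\label{eq:sylv}
\det F\,\det\alpha=\det\widetilde F\,\det\beta.
\end{equation}
As $\Tr Q=rK$, some site $j$ satisfies $\Tr Q_{jj}\le dK/N$. By \eqref{eq:schur}, \eqref{eq:compare} and \eqref{eq:errors} with $E=\{j\}$,
\[
\frac N{dK}\le (Q_{jj})^{-1}\le C\widetilde F+6\gamma\frac NK.
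\]
For $C_*$ large this gives $\widetilde F\ge cN/K$, and hence $\widetilde F\ge c(N/K+\sigma\beta^{-1}\sigma^*)$. Using Sylvester's identity again,
\begin{equation}\label{eq:det2}
\det\widetilde F\,\det\beta\ge c\det\Big(\frac NK\beta+\sigma^*\sigma\Big)
=c\det\Big(\frac NK+N\sum_kB_k^*B_k+\sigma^*\sigma\Big).
\end{equation}
We next replace $\sigma$ by $A$. Both $\sigma_E\beta_E^{-1}\sigma_E^*$ and $\alpha_E$ are at most $(Q_{EE})^{-1}$, so \eqref{eq:schur} implies
\begin{equation}\label{eq:T}
\|\beta_E^{1/2}T_{EE}\|^2\le\|Q_{EE}\|,\qquad \|\alpha_E^{1/2}Q_{EE}\|^2\le\|Q_{EE}\|,\qquad \|B_kT_{EE}\|^2\le\frac2K\|Q_{EE}\|.
\end{equation}
The third bound follows from the first and $KB_k^*B_k\le2\beta_E$. We sum it over singletons and use the Cauchy--Schwarz inequality:
\[
\|B_k[T]\|\le\sqrt{2/K}\,\sum_j(\Tr Q_{jj})^{1/2}\le\sqrt{2dN}.
\]
By the definition of $\sigma$, it follows that $A^*A\le2\sigma^*\sigma+CN\sum_kB_k^*B_k$. Combining this with \eqref{eq:sylv}, \eqref{eq:det2} and Lemma~\ref{lem:cap}, we obtain
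\[
\det F\,\det\alpha\ge c\det\Big(\frac NK+M'\Big)\ge c'\det\Big(\frac NK+M\Big)=c'\Big(\frac NK\Big)^r\det\alpha.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:det}]
By \eqref{eq:upper} and Lemma~\ref{lem:lower}, the smallest eigenvalue of $F$ is at least $c\Lambda^{1-d}N/K$. For $C_*$ large we can absorb the term containing $\gamma$ in \eqref{eq:FE}, and we get
\begin{equation}\label{eq:coercive}
F_E\ge c\Lambda^{1-d}\frac NK,\qquad E\in\cE.
\end{equation}
The bound on $R_{EE}$ follows from \eqref{eq:FE}, and the bound on $B_kT_{EE}$ follows from \eqref{eq:T}. Finally, let $w=T_{EE}B_ky$ with $\|y\|=1$. By \eqref{eq:schur} we have $\sigma_ET_{EE}=1-\alpha_EQ_{EE}$. So \eqref{eq:compare} and \eqref{eq:T} give
\[
\|\beta_E^{1/2}w\|\le\|Q_{EE}\|^{1/2}\|B_k\|,\qquad
\|\alpha^{-1/2}\sigma_Ew\|\le1+C\|Q_{EE}\|^{1/2}\|B_k\|.
\]
Thus $w^*F_Ew\le C(1+\Lambda N\|Q_{EE}\|)$, and \eqref{eq:coercive} gives the bound on $T_{EE}B_k$.
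\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:iso}}\label{app:iso}

Write $\eps=\eps_0=1/200$. Let $\mathcal Q$ be the family of nonnegative quadratic forms on $\rr^N$ consisting of
\[
y\mapsto N\Tr(\Im G)_{yy}\qquad\text{and}\qquad y\mapsto N\|G_{ye_i}\cB_k\|_\HS^2\quad(i\in[N],\ k\in[n]).
\]
Put $\Omega(y)=\max_{\omega\in\mathcal Q}\omega(y)$ and $\omega_0(y)=N\Tr R_{yy}$. Let $\mathcal Y=\{y\in\rr^N:|y_i|\le|x_i|\text{ for all }i\}$. For each $b$ choose a $1/4$-net of the unit sphere of $\rr^{E_b}$ that is closed under sign changes of the coordinates and has at most $18^\ell$ points. Let $\mathcal N$ be the union of these nets.

\emph{Step 1: reduction to a smooth observable.} The function $\sqrt\Omega$ is a seminorm, and $\Omega(e_j)\le N^\eps$ when $L$ is regular. Suppose that $L$ is regular and $\Omega(x)>N^{2\eps}$. Then the first of the truncations $y=(x_1,\dots,x_s,0,\dots,0)$ with $\Omega(y)>N^{2\eps}$ satisfies $\Omega(y)\le4N^{2\eps}$. Hence the event in the proposition is covered by $O(N^2)$ events of the form
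\[
\mathcal A=\{L\text{ is $C_2$-regular},\ \Omega(y)\le4N^{2\eps},\ \omega_*(y)\ge\lambda\}.
\]
Here $y\in\mathcal Y$ is deterministic, and either $\omega_*\in\mathcal Q$ and $\lambda=N^{2\eps}$, or $\omega_*=\omega_0$ and $\lambda=C_3\log N$. As $D$ is arbitrary, it suffices to show that $\pp(\mathcal A)\le CN^{-D}$.

Fix $\omega_*$ and $\lambda$. Let $z_a(S,y)$ run through the functions
\[
\omega(e_j)-N^\eps,\qquad \omega_0(p)-dC_2\log N,\qquad \omega(y)-4N^{2\eps},\qquad \lambda-\omega_*(y),
\]
with $\omega\in\mathcal Q$, $j\in[N]$ and $p\in\mathcal N$. There are at most $N^5$ of them. So $\Theta(S,y)=\log\sum_ae^{z_a}$ satisfies $\Theta\ge\max_az_a$ always, and $\Theta\le5\log N$ on $\mathcal A$. If $\Sigma$ is a diagonal matrix of signs, replacing each $S_k$ by $\Sigma S_k\Sigma$ replaces $G$ by $\Sigma G\Sigma$. Therefore
\begin{equation}\label{eq:gauge}
\Theta(\Sigma S\Sigma,\Sigma y)=\Theta(S,y).
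\end{equation}

\emph{Step 2: random signs.} Let $\Sigma$ be uniformly distributed. We claim that for $C_3$ large, for every fixed $S$ and every $y\in\mathcal Y$,
\begin{equation}\label{eq:signs}
\pp_\Sigma\big(\Theta(S,\Sigma y)\le6\log N\big)\le N^{-D}.
\end{equation}
We may assume that this event is not empty. Then $\Omega(e_j)\le2N^\eps$ for all $j$, and $\omega_0(p)\le\kappa\|p\|^2$ whenever $p$ is supported in one interval $E_b$, where $\kappa=2(dC_2+6)\log N$. On the event we have $\omega_*(\Sigma y)\ge\lambda-6\log N$.

By the Hanson--Wright inequality \cite{HW}, a nonnegative quadratic form in independent signs, with matrix $M$, is at most $C(\Tr M+\|M\|\log N)$ with probability at least $1-N^{-D}$. If $\omega_*\in\mathcal Q$, the trace is $\sum_jy_j^2\omega_*(e_j)\le2N^\eps$, and \eqref{eq:signs} follows. If $\omega_*=\omega_0$, the coordinates in $E_1$ contribute at most $\sqrt\kappa$ to $\sqrt{\omega_0(\Sigma y)}$. The form in the remaining signs has trace at most $\kappa$. Its norm is at most $\kappa/\ell$. Indeed, $\|y_{E_b}\|_\infty^2\le\|x_{E_{b-1}}\|^2/\ell$ by the ordering of $x$, so for $w\in\rr^N$,
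\[
\omega_0\big((w_iy_i)_{i\notin E_1}\big)^{1/2}\le\sqrt\kappa\sum_{b\ge2}\|y_{E_b}\|_\infty\|w_{E_b}\|\le\sqrt{\kappa/\ell}\,\|w\|.
\]
Thus $\omega_0(\Sigma y)\le C\kappa$ with probability at least $1-N^{-D}$, which proves \eqref{eq:signs}.

\emph{Step 3: derivatives.} Let $\partial$ be the derivative in the $k$th coordinate of $\xi_{ij}$, $i<j$. Then $\partial H=\cB_k\otimes(e_ie_j^\tp+\sg_ke_je_i^\tp)$, and
\[
\partial G=-(G\,\partial H)G,\qquad \partial\Im G=-(G\,\partial H)\Im G-\Im G\,(G\,\partial H)^*.
\]
Suppose that $\Theta\le6\log N$, and let $p,p'$ be among $y$, the $e_j$ and the elements of $\mathcal N$. Then $\Omega(p),\Omega(p')\le5N^{2\eps}$, so
\[
\|G_{pe_i}\cB_k\|\le CN^{\eps-1/2},\qquad \|(\Im G)_{pp'}\|\le CN^{2\eps-1}.
\]
Each derivative in $\xi$ inserts one more factor of the first kind, or its adjoint. Each derivative in $y$ replaces $y$ by a coordinate vector. Hence a derivative of $z_a$ of order $m$ in $\xi$ and $m'$ in $y$, with $1\le m+m'\le9$, is $O(N^{2\eps+m(\eps-1/2)})$. The derivatives of $\Theta$ are polynomials in averages, with weights $e^{z_a-\Theta}$, of products of derivatives of the $z_a$. We conclude that
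\begin{equation}\label{eq:der}
|\partial_\xi^m\partial_y^{m'}\Theta|\le CN^{3\eps(m+m')-m/2}\qquad\text{on }\{\Theta\le6\log N\}.
\end{equation}

\emph{Step 4: comparison.} Index the off-diagonal entries by unordered pairs $e=\{i,j\}$. For $\theta=(\theta_e)$ with $\theta_e\in[-1,1]$, let $S^\theta$ be obtained from $S$ by multiplying each $\xi_e$ by an independent sign of mean $\theta_e$. Fix a smooth $\chi$ with $1_{(-\infty,0]}\le\chi\le1_{(-\infty,1/2]}$. For bounded integers $\nu\ge0$ set
\[
f_\nu=\chi(\Theta-5\log N-\nu),\qquad \Phi_\nu(\theta,y)=\ee f_\nu(S^\theta,y),\qquad \pi_\nu=\sup_{\theta,\ y\in\mathcal Y}\Phi_\nu(\theta,y).
\]
Taking $\theta\equiv1$ shows that $\pp(\mathcal A)\le\pi_0$. The law of $S^0$ is invariant under conjugation by $\Sigma$, so \eqref{eq:gauge} and \eqref{eq:signs} give $\Phi_\nu(0,y)\le N^{-D}$.

The function $\Phi_\nu$ is affine in each $\theta_e$. Differentiating in $\theta_e$ replaces a function $f$ of $\xi_e$ by
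\[
\frac{f(\xi_e)-f(-\xi_e)}2=\xi_e\cdot\nabla f(0)+\frac14\int_{-1}^1(1-|s|)^2\big((\xi_e\cdot\nabla)^3f\big)(s\xi_e)\,ds,
\]
and the linear term has mean zero. We apply this to $m\le3$ distinct pairs, together with $3-m$ derivatives in $y$. By \eqref{eq:der}, the resulting derivatives of $f_\nu$ are $O(N^{27\eps-3m/2})$ everywhere. They vanish unless $\Theta\le5\log N+\nu+1/2$ at the intermediate point. With overwhelming probability all $\|\xi_e\|\le N^\eps$. In that case, by \eqref{eq:der} and continuity, moving the $m$ entries from such a point to their values in $S^\theta$ changes $\Theta$ by $O(N^{4\eps-1/2})$, and so $f_{\nu+1}(S^\theta,y)=1$. Therefore, for $m=1,2,3$ and $y\in\mathcal Y$,
\begin{equation}\label{eq:thetader}
|\partial_{\theta_{e_1}}\cdots\partial_{\theta_{e_m}}\partial_y^{3-m}\Phi_\nu|\le CN^{36\eps-3m/2}(\pi_{\nu+1}+N^{-D}).
\end{equation}

By \eqref{eq:gauge}, for each $i$ the function $\Phi_\nu$ is unchanged when $y_i$ and all $\theta_{il}$ change sign. Fix $i\ne j$. Let $\psi(a,b)$ be the value of $\partial_{\theta_{ij}}\Phi_\nu$ after multiplying $y_i$ and $(\theta_{il})_{l\ne i,j}$ by $a$, and $y_j$ and $(\theta_{jl})_{l\ne i,j}$ by $b$. As $\partial_{\theta_{ij}}\Phi_\nu$ does not depend on $\theta_{ij}$, the function $\psi$ is odd in $a$ and in $b$. So $\psi(1,1)=\int_0^1\int_0^1\partial_a\partial_b\psi\,da\,db$, and \eqref{eq:thetader} gives
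\[
|\partial_{\theta_{ij}}\Phi_\nu|\le CN^{36\eps-3/2}\big(|x_i|+N^{-1/2}\big)\big(|x_j|+N^{-1/2}\big)(\pi_{\nu+1}+N^{-D}).
\]
We sum over $i,j$, using $\sum_i|x_i|\le\sqrt N$, and integrate along the segment from $0$ to $\theta$. Since $36\eps-1/2<-1/4$, this yields $\pi_\nu\le2N^{-D}+N^{-1/4}\pi_{\nu+1}$. After $\lceil4D\rceil$ iterations, and using $\pi_\nu\le1$, we obtain $\pi_0\le CN^{-D}$. \qed

\section{Concentration estimates}\label{app:conc}

We first record the standard inequalities that we use. Let $(x_j,y_j)$, $j\le N$, be independent pairs of centered real random variables. Let $M$ be a deterministic matrix, and let $\varrho(M)$ be the largest Euclidean norm of its rows and columns. If the variables are uniformly sub-Gaussian, then for $t\ge1$,
\begin{equation}\label{eq:HW}
\pp\Big(|x^\tp My-\ee x^\tp My|>C\big(\sqrt t\|M\|_\HS+t\|M\|\big)\Big)\le Ce^{-t}.
\end{equation}
If instead they have bounded fourth moments and are bounded in absolute value by $b\ge1$, then
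\begin{equation}\label{eq:GLZ}
\pp\Big(|x^\tp My-\ee x^\tp My|>C\big(\sqrt t\|M\|_\HS+t\|M\|+t^2b^2\varrho(M)\big)\Big)\le Ce^{-t},
\end{equation}
with $C$ independent of $b$. In both cases Bernstein's inequality controls the diagonal terms. In the off-diagonal terms we may replace $y$ by an independent copy, by the decoupling inequality for tail probabilities \cite{dlPMS}. Then \eqref{eq:HW} is the Hanson--Wright inequality \cite{HW}, and \eqref{eq:GLZ} is the exponential inequality of Gin\'e, Lata{\l}a and Zinn \cite[Theorem 3.3]{GLZ} for the kernels $M_{ij}x_iy_j$.

Next, let $W$ have at most $N$ rows and columns, and independent centered entries with uniformly bounded moments and $L^4$ norms at most $\mu$. With overwhelming probability,
\begin{equation}\label{eq:norm}
\|W\|\le C\mu\sqrt N+N^{1/3}.
\end{equation}
To see this, truncate the entries at $N^{1/4}$ and recenter them. Lata{\l}a's theorem \cite{Lat} bounds the expected norm by $C\mu\sqrt N$. Talagrand's inequality for convex Lipschitz functions \cite{Tal} bounds the probability of a deviation $s$ by $C\exp(-cs^2/\sqrt N)$.

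Finally, $m\ge p$ real polynomials of degree at most $k$ in $p$ variables take at most $(Ckm/p)^p$ sign patterns in $\{-,0,+\}^m$ \cite{Warren,PR}.

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Extend $G^{(E)}$ by zero. By the Schur complement formula, $G-G^{(E)}$ has rank at most $2d|E|$, and its norm is at most $2$. The partial trace does not increase the trace norm, so
\begin{equation}\label{eq:rank}
\|[G]-[G^{(E)}]\|\le4d|E|,\qquad |\Tr G-\Tr G^{(E)}|\le4d|E|.
\end{equation}
We may therefore replace $[G]$ by $[G^{(E)}]$ in $\Delta_E$.

Condition on $S^{(E)}$, which is independent of the $W_k$, and fix the dimensions of the pencil. Its coefficients are described by a bounded number of real parameters. The real and imaginary parts of the entries of $G^{(E)}$ lie in $[-1,1]$. They have the form $f/f_0$, where $f$ and $f_0=|\det(H^{(E)}-\ii)|^2>0$ are polynomials of degree $O(N)$ in the parameters. The polynomials $f-aN^{-10}f_0$, with $a\in\mathbb Z$ and $|a|\le N^{10}$, take at most $N^C$ sign patterns. Choose one pencil for each pattern. Every $G^{(E)}$ is entrywise within $2N^{-10}$ of the resolvent of a chosen pencil. Outside an event of negligible probability the entries of the $W_k$ are at most $N$, and then this approximation changes $W_k^\tp G^{(E)}W_l-\delta_{kl}[G^{(E)}]$ by $O(N^{-5})$. It is thus enough to treat the chosen pencils.

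Regard $G^{(E)}$ as an array of at most $(2d)^2$ matrices $M$, each with rows and columns indexed by $E^c$. From $GG^*=G^*G=\Im G$, applied to the minor, we get
\[
\|M\|\le1,\qquad \|M\|_\HS^2\le\Tr\Im G^{(E)},\qquad \varrho(M)^2\le\max_j\Tr(\Im G^{(E)})_{jj}.
\]
Let $p,p'$ range over a $1/4$-net of the unit sphere of $\rr^E$ with at most $9^{|E|}$ points. Then
\[
\|W_k^\tp MW_l-\delta_{kl}\Tr M\|\le4\max_{p,p'}|x^\tp My-\ee x^\tp My|,\qquad x=W_kp,\quad y=W_lp'.
\]
The pairs $(x_j,y_j)$ are independent and centered, and the union bound has at most $N^C81^{|E|}$ terms. In case (i) the variables are uniformly sub-Gaussian, and we apply \eqref{eq:HW} with a large multiple of $t$. In case (ii) their moments are uniformly bounded by Rosenthal's inequality. We truncate them at $N^{\eps/3}$ and recenter, which with overwhelming probability produces an error $O(N^{-5})$. We then apply \eqref{eq:GLZ} with $t$ a large multiple of $\log N$. In both cases the claim follows from \eqref{eq:rank}.
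\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
The bound on $\|S_k\|$ follows from \eqref{eq:norm} for the strictly triangular parts, and from the moment bounds for the diagonal.

Let $\tau$ and $m$ be large constants, and partition $[N]$ into $m$ sets of size at most $2N/m$. Fix one of them, $E$. For each pair with exactly one index in $E$, take $\xi_{ij}1_{\{\|\xi_{ij}\|\le\tau\}}$, center it, and multiply it by the inverse square root of its covariance matrix. Call the result $\xi'_{ij}$, and leave the other entries unchanged. We have $\|\xi'_{ij}\|\le4\tau$, and the moment bounds show that $\xi_{ij}-\xi_{ij}'$ has $L^4$ norm at most $C/\tau$. By \eqref{eq:norm}, $\|W_k-W_k'\|\le C\sqrt N/\tau$ with overwhelming probability.

The modified family has the same minor $S^{(E)}$, and Lemma~\ref{lem:conc}(i) applies to it with $t=3N/m$. Using \eqref{eq:rank} for both families, we find that with overwhelming probability all pencils of size at most $d$ satisfy
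\[
\|\Delta_E\|\le C(\tau)\frac N{\sqrt m}+C\frac N\tau\le\frac N{2d},
\]
where we choose first $\tau$ and then $m$.

Now let $L$ and $v$ be as in the statement. Multiplying $L$ on the left by a contraction, we may assume that $N\sum_kB_kB_k^*=I_{r+1}$. Since $\dim\ker L^*\ge N$, we have $\Tr(1+\lambda^2LL^*)^{-1}\ge N$ for every $\lambda$. So \eqref{eq:basic} for the pencil $\lambda L$ gives $\lambda^2/2\le m(r+\lambda^2\|Lv\|^2)$. Letting $\lambda\to\infty$, we obtain $\|Lv\|^2\ge1/(2m)$.
\end{proof}

\section{Linear algebra}\label{app:alg}

\begin{proof}[Proof of Lemma~\ref{lem:alg}]
(i) Let $t\ge0$ be maximal such that the vectors $w(S)u$, indexed by the words $w$ of length at most $t$, are linearly independent. As $P(S)u=0$, we have $t\le q-1$. Their span $U$ contains $u$ and has dimension $r=1+n+\dots+n^t$. The space $U+\sum_kS_kU$ is spanned by the $1+nr$ vectors indexed by the words of length at most $t+1$. These are dependent, so its dimension is at most $nr$.

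(ii) Write the kernel vector as $(Z\otimes I)v$, where $v$ is a frame with $r$ components and $Z$ is injective. Let $r'$ be the rank of $(AZ,B_1Z,\dots,B_nZ)$. Then $N>\dim\ker L\ge\dim\ker LZ\ge(r-r')N$, so $r'\ge r$. The equation $LZv=0$ therefore gives at least $r$ independent relations among the $(n+1)r$ vectors $v^a,S_kv^a$.

(iii) Since $\Im G=(1+H^2)^{-1}$, it is enough to show that $\Tr\Pi_{jj}\le\delta\Tr\Pi$ for each eigenprojection $\Pi$ of $H$. If $\Pi$ has rank at least $N$, this holds because $\Tr\Pi_{jj}\le2d\le\delta N$. Otherwise we apply (ii) to the pencil $H-\lambda$, where $\lambda$ is the eigenvalue. The components of each unit vector $\psi$ in the range of $\Pi$ span a subspace in $\mathcal U_{2d}$, so $\|\psi_j\|^2\le\delta$. We sum this over an orthonormal basis of the range.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AK} J.~Alt and T.~Kr\"uger. Local elliptic law. \emph{Bernoulli} 28 (2022).

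\bibitem{And} G.~W. Anderson. A local limit law for the empirical spectral distribution of the anticommutator of independent Wigner matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 51 (2015).

\bibitem{BL} L.~Benigni and P.~Lopatto. Optimal delocalization for generalized Wigner matrices. \emph{Adv. Math.} 396 (2022).

\bibitem{BU} \emph{Bulk universality for polynomials of Wigner matrices}. Preprint, arXiv:2612.10014.

\bibitem{CL} G.~Cipolloni and B.~Landon. Optimal delocalization for non-Hermitian eigenvectors. arXiv preprint, September 2025.

\bibitem{CKMYZ} B.~Collins, Y.~Kitagawa, A.~Miyagawa, W.~Yuan and P.~Zhong. Brown measures and spectral convergence for arbitrary GUE polynomials. arXiv:2611.12785.

\bibitem{CGH} N.~Cook, A.~Guionnet and J.~Husson. Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 58 (2022).

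\bibitem{dlPMS} V.~H. de la Pe\~na and S.~J. Montgomery-Smith. Decoupling inequalities for the tail probabilities of multivariate $U$-statistics. \emph{Ann. Probab.} 23 (1995).

\bibitem{EKN} L.~Erd\H{o}s, T.~Kr\"uger and Y.~Nemish. Local laws for polynomials of Wigner matrices. \emph{J. Funct. Anal.} 278 (2020).

\bibitem{ESY} L.~Erd\H{o}s, B.~Schlein and H.-T. Yau. Semicircle law on short scales and delocalization of eigenvectors for Wigner random matrices. \emph{Ann. Probab.} 37 (2009).

\bibitem{EX} L.~Erd\H{o}s and Y.~Xu. Small deviation estimates for the largest eigenvalue of Wigner matrices. \emph{Bernoulli} 29 (2023).

\bibitem{Forster} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65 (2002).

\bibitem{FKN} J.~Fronk, T.~Kr\"uger and Y.~Nemish. Norm convergence rate for multivariate quadratic polynomials of Wigner matrices. arXiv:2308.16778.

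\bibitem{GGOW} A.~Garg, L.~Gurvits, R.~Oliveira and A.~Wigderson. Operator scaling: theory and applications. \emph{Found. Comput. Math.} 20 (2020).

\bibitem{GLZ} E.~Gin\'e, R.~Lata{\l}a and J.~Zinn. Exponential and moment inequalities for $U$-statistics. In \emph{High Dimensional Probability II}, Birkh\"auser, 2000.

\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. \emph{Ann. of Math.} 162 (2005).

\bibitem{Han1} Y.~Han. Brown measure convergence for the spectrum of polynomials in Ginibre matrices. arXiv:2606.01664.

\bibitem{Han2} Y.~Han. Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints. arXiv:2611.20657.

\bibitem{HK} J.~Henheik and A.~Knowles. Bernoulli flow for Erd\H{o}s--R\'enyi graphs. arXiv:2609.15566.

\bibitem{KY} A.~Knowles and J.~Yin. Anisotropic local laws for random matrices. \emph{Probab. Theory Related Fields} 169 (2017).

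\bibitem{Lat} R.~Lata{\l}a. Some estimates of norms of random matrices. \emph{Proc. Amer. Math. Soc.} 133 (2005).

\bibitem{Nem} Y.~Nemish. Local law for the product of independent non-Hermitian random matrices with independent entries. \emph{Electron. J. Probab.} 22 (2017).

\bibitem{Osman} M.~Osman. Precise delocalisation and Gumbel laws for eigenvectors of Wigner matrices. arXiv:2609.11630.

\bibitem{PR} R.~Pollack and M.-F. Roy. On the number of cells defined by a set of polynomials. \emph{C. R. Acad. Sci. Paris S\'er. I} 316 (1993).

\bibitem{HW} M.~Rudelson and R.~Vershynin. Hanson--Wright inequality and sub-Gaussian concentration. \emph{Electron. Commun. Probab.} 18 (2013).

\bibitem{RV} M.~Rudelson and R.~Vershynin. Delocalization of eigenvectors of random matrices with independent entries. \emph{Duke Math. J.} 164 (2015).

\bibitem{Tal} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81 (1995).

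\bibitem{Tyler} D.~E. Tyler. A distribution-free $M$-estimator of multivariate scatter. \emph{Ann. Statist.} 15 (1987).

\bibitem{VW} V.~Vu and K.~Wang. Random weighted projections, random quadratic forms and random eigenvectors. \emph{Random Structures Algorithms} 47 (2015).

\bibitem{Warren} H.~E. Warren. Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.} 133 (1968).

\end{thebibliography}

\end{document}
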